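\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\NN}{\mathbb N}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\bk}{\mathbf k}
\newcommand{\bl}{\mathbf l}
\newcommand{\bn}{\mathbf n}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\covol}{covol}
\DeclareMathOperator{\dist}{dist}

\title{Khintchine's theorem without monotonicity on curved hypersurfaces}
\author{Claude}
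\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We remove the monotonicity assumption from Khintchine's theorem on every smooth
surface in $\RR^3$ with almost everywhere non-zero Gaussian curvature. More
generally, let $S\subset\RR^n$, $n\ge3$, be a smooth hypersurface with two
non-zero principal curvatures almost everywhere. For an arbitrary function
$\psi$, almost every point of $S$ is simultaneously $\psi$-approximable if and
only if $\sum\psi(q)^n$ diverges. We also prove the inhomogeneous Khintchine
theorem on $S$, for every shift, with the denominators confined to an arbitrary
set of integers. The proof rests on a count of the rational planes in $\RR^7$
that are nearly tangent to a cone.
\end{abstract}

\tableofcontents

\section{Introduction and Statement of Results}

This article is about simultaneous rational approximation to the points of a
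hypersurface, when the accuracy demanded of each denominator is prescribed
freely. For $\psi:\NN\to[0,\infty)$ and $\gamma\in\RR^n$ put
\[
W^\gamma(\psi)=\{x\in\RR^n:\ \|qx-\gamma\|<\psi(q)\text{ for infinitely many }q\in\NN\},
\]
where $\|\cdot\|$ is the distance to $\ZZ^n$ in the maximum norm. Call a
$C^\infty$ hypersurface $S\subset\RR^n$ \emph{curved} if at least two of its
principal curvatures are non-zero at almost every point. The words ``null'' and
``full'' refer to surface measure on $S$.

\begin{theorem}\label{thm:main}
Let $n\ge3$, let $S\subset\RR^n$ be a curved hypersurface, let
$\gamma\in\QQ^n$, and let $\psi:\NN\to[0,\infty)$ be arbitrary. Then
\begin{equation}\label{eq:dichotomy}
S\cap W^\gamma(\psi)\ \text{ is }\
\begin{cases}
\text{null}&\text{if }\ \sum_{q}\psi(q)^n<\infty,\\[1ex]
\text{full}&\text{if }\ \sum_{q}\psi(q)^n=\infty.
\end{cases}
\end{equation}
\end{theorem}

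For Lebesgue measure on $\RR^n$ the role of monotonicity is now understood.
Gallagher~\cite{Gal} removed it from Khintchine's theorem for $n\ge2$ and
$\gamma=0$. His argument covers all $\gamma$ when $n\ge3$, and Allen,
Hauke-Treuer and Ram\'irez~\cite{AHR} recently treated all $\gamma$ when $n=2$.
Theorem~\ref{thm:main} carries Gallagher's theorem over to dependent variables.

On manifolds, the theory for \emph{monotonic} $\psi$ was developed under
curvature conditions by Dodson, Rynne and Vickers~\cite{DRV}, and for planar
curves in~\cite{BDV,VV}. General non-degenerate manifolds were treated by
Beresnevich~\cite{Ber}, Beresnevich and Yang~\cite{BY}, and Beresnevich and
Datta~\cite{BD}. For non-monotonic $\psi$ there are convergence theorems of
Beresnevich, Vaughan, Velani and Zorin~\cite{BVVZ}, Simmons~\cite{Sim} and
Huang~\cite{HuaP}; see also the discussion in~\cite{CSTY}. The convergence half
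of~\eqref{eq:dichotomy} follows from the estimates in~\cite{BVVZ}, and we claim
no novelty for it. The new content is the divergence half. We know of no earlier
divergence theorem for arbitrary $\psi$ on a non-degenerate proper submanifold.

\subsubsection*{Arbitrary shifts and restricted denominators}

\begin{theorem}\label{thm:inhom}
Let $n\ge3$ and let $S\subset\RR^n$ be a curved hypersurface. Then
\eqref{eq:dichotomy} holds for every $\gamma\in\RR^n$ and every $\psi$ that is
non-increasing on its support. The support may be any subset of $\NN$.
\end{theorem}

For example, let $q_1<q_2<\cdots$ be any positive integers and let
$\gamma\in\RR^3$. At almost every point $x$ of a curved surface in $\RR^3$, the
inequality $\|q_jx-\gamma\|<(j\log j)^{-1/3}$ has infinitely many solutions.
This becomes false if $\log j$ is replaced by $(\log j)^{1+\eps}$.

Two cases are not reached. One is that of planar curves. The other is that of an
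irrational $\gamma$ combined with a completely arbitrary $\psi$. The rationality
of $\gamma$ is needed for a single averaging step, explained at the end of
Section~\ref{sec:model}.

\subsubsection*{Asymptotic notation}

We use $\ll$, $\gg$ and $\asymp$ in the usual way, and $e(t)=e^{2\pi it}$.
Lebesgue measure is $\lambda$ and the Euclidean norm is $|\cdot|$. The letters
$c$ and $C$ denote small and large positive constants, which may change from
line to line. A dyadic parameter runs over powers of $2$.

\section{Heuristics and a model problem}\label{sec:model}

This section is motivation only. A slicing argument reduces both theorems to
$n=3$. Let $M\subset(Q,2Q]$ have $K^3$ elements, let $\psi=1/K$ on $M$, and put
$R=QK$. The sets $E_q=\{x:\|qx-\gamma\|<1/K\}$, $q\in M$, have total measure
about $1$ with respect to a smooth measure $\mu$ on $S$. We want their union to
have measure $\gg1$.

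\paragraph*{Overlaps.}
In $\RR^3$ two such sets are correlated only through the solutions of
$qk+rl=0$. On a surface every pair of frequencies contributes:
\[
\mu(E_q\cap E_r)\approx K^{-6}\sum_{|k|,|l|\le K}e(-(k+l)\cdot\gamma)\,\widehat\mu(qk+rl).
\]
A typical term of the sum has size $1/R$. Absolute values therefore suffice only
for $K\le Q^{1/5}$, whereas $K$ can be as large as $Q^{1/3}$.

\paragraph*{From overlaps to tangent planes.}
Since $M$ is arbitrary, we apply Cauchy--Schwarz and extend the sum to all
$(q,r)$. As in the method of Bombieri and Iwaniec~\cite{BI}, the mean square
becomes a spacing problem. We have
$\widehat\mu(\xi)\approx|\xi|^{-1}e(F(\xi))$, where $F$ is the support function
of $S$. Poisson summation then leads us to count the rank two sublattices of
$\ZZ^7$, of covolume about $X=K^2$, that are nearly tangent to the cone
\[
F(\xi)-F(\xi')=j .
\]
When $K^3\asymp Q$, the expected order of magnitude of this count is exactly what
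is needed. Not even a logarithm may be lost. To add up different values of $K$ we
also need a gain when $K^3$ is smaller than $Q$.

\paragraph*{Counting the planes.}
To each ray of the cone we attach a unimodular lattice in $\RR^7$, in which the
planes tangent along that ray have bounded covolume. If the successive minima of
this lattice lie in $[1/h,h]$, there are at most about $h^6$ such planes. Huang's
count of rational points near surfaces~\cite{Hua} shows that depth $h$ in the
cusp occurs with probability $O(h^{-7})$, as long as $h\le X^c$. This gives a
bound without loss. Deeper excursions are controlled by a height function in the
style of Eskin, Margulis and Mozes~\cite{EMM}, after a small part of $S$ has been
removed. The removal of a special part of the manifold goes back to~\cite{BY}.

\paragraph*{Beyond the model problem.}
Suppose $\psi(q)=1/K_1$ and $\psi(r)=1/K_2$, with $K_1<K_2$ and $q$ much larger
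than $r$. The mean square then loses a factor $K_2/K_1$. For $\gamma=0$ we
recover it by noting that a point approximated with denominators $q$ and $r$ is
also approximated with denominator $q+tr$, for each $t<K_2/K_1$. This works for
rational $\gamma$ too. In Theorem~\ref{thm:inhom} such pairs do not occur.

\section{Preliminaries}

For $q,r\in\NN$ write $q/r=q'/r'$ in lowest terms.

\subsection{Reduction to surfaces}

\begin{lemma}\label{lem:slice}
Let $n\ge4$, $\gamma\in\RR$ and $\sum\psi(q)^n=\infty$. Then
$\sum_q\psi(q)^{n-1}\one_{\|qz-\gamma\|<\psi(q)}=\infty$ for almost every
$z\in\RR$.
\end{lemma}

\begin{proof}
We may assume that $\psi(q)=1/K(q)$ on the support of $\psi$, with $K(q)\ge2$
dyadic. Put $\Psi=\sum_{q\le N}\psi(q)^n$. The $N$th partial sum of our series
has mean $2\Psi$ on $[0,1]$. By Parseval and Cauchy--Schwarz, the indicators for
$q$ and $r$ have covariance $\ll(K(q)K(r)q'r')^{-1/2}$.

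For fixed $q$, distinct $r$ give distinct pairs $(q',r')$. Hence
$\sum_{r\in M'}(q'r')^{-1/2}\ll(\#M')^{3/5}$ for any finite set $M'$. By
symmetry, the sum over $M\times M'$ is $\ll(\#M\,\#M')^{4/5}$. At most $K^n\Psi$
integers $q\le N$ have $K(q)=K$. So the variance is
\[
\ll\sum_{K,K'}(KK')^{1/2-n/5}\,\Psi^{8/5}\ll\Psi^{8/5},
\]
and Chebyshev's inequality finishes the proof.
\end{proof}

\begin{proposition}
It suffices to prove Theorems~\ref{thm:main} and~\ref{thm:inhom} for $n=3$.
\end{proposition}

\begin{proof}
Take a point of $S$ at which the second fundamental form has rank at least two.
Consider the $3$-dimensional subspaces that are transversal to $S$ there and meet
the tangent space in a plane on which this form is non-degenerate. They form a
non-empty open set, so one of them is rational.

A change of variables in $GL_n(\ZZ)$ preserves $\QQ^n$ and distorts $\|\cdot\|$ by
a bounded factor. We may therefore assume that $S$ is locally a graph
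$\{(u,f(u,z),z)\}$, with $u\in\RR^2$, $z\in\RR^{n-3}$ and
$\det\partial_u^2f\ne0$. Let $\gamma''$ consist of the last $n-3$ coordinates of
$\gamma$, and put $\psi_z(q)=\psi(q)\one_{\|qz-\gamma''\|<\psi(q)}$.

For almost every $z$, the series $\sum\psi_z(q)^3$ converges if and only if
$\sum\psi(q)^n$ does. One direction follows by integrating in $z$, the other by
$n-3$ applications of Lemma~\ref{lem:slice}. If $\psi$ is non-increasing on its
support, so is $\psi_z$. Now apply the case $n=3$ to each slice and use Fubini's
theorem.
\end{proof}

\subsection{Stationary phase and the generic part of the surface}

From now on $n=3$. Working locally, we take $S=\{x(u)=(u,f(u)):u\in U\}$. Here $U$
is an open disc on which $f$ has bounded derivatives, $\det f''\neq0$, and
$\nabla f$ is injective. Fix a closed disc $D$ whose concentric dilate $4D$ lies
in $U$. Implied constants may depend on $f$, $\gamma$ and $D$. We write $\ll_*$
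when the constant is independent of $D$.

Let $\bn(u)=(-\nabla f(u),1)$ and $\cC=\{t\bn(u):t\ne0,\ u\in U\}$. For
$\xi=t\bn(u)$ put $u(\xi)=u$ and $F(\xi)=\xi\cdot x(u)$. Then $F$ is homogeneous
of degree one, $\nabla F(\xi)=x(u(\xi))$, and the Hessian of
$F(\,\cdot\,,\cdot\,,1)$ is non-degenerate. For a function $w$ on $U$, let
$\mu_w$ be the image of $w(u)\,du$ on $S$, and put
$\widehat\mu_w(\xi)=\int e(\xi\cdot x)\,d\mu_w(x)$.

Suppose $w$ is supported in a fixed compact subset of $U$ and
\begin{equation}\label{eq:deriv}
\partial^\alpha w\ll_\alpha H^{12|\alpha|}\quad\text{for all }\alpha,
\end{equation}
where $H\ge1$. Stationary phase \cite[Theorems 7.7.1 and 7.7.5]{Hor} gives
\begin{equation}\label{eq:decay}
\widehat\mu_w(\xi)\ll H^{100}|\xi|^{-1}.
\end{equation}
Call $\chi$ a \emph{cutoff} if it is supported in $\frac12\le|\xi|\le2$ and each
of its derivatives is $O(1)$. For $T\ge H^{100}$, the stationary phase expansion
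to a high fixed order gives
\begin{equation}\label{eq:sp}
\chi(\xi/T)\,\widehat\mu_w(\xi)=T^{-1}e(F(\xi))\,a(\xi/T)+O(T^{-100}).
\end{equation}
Here $\partial^\alpha a\ll_\alpha H^{12|\alpha|}$, and $a$ is supported where
$\xi\in\cC$, $|\xi|\asymp1$ and $u(\xi)\in\supp w$.

For a Schwartz function $\phi$ on $\RR^3$ and $K\ge1$, put
\[
\phi_{q,K}(x)=\sum_{v\in\ZZ^3}\phi(K(qx-\gamma-v))
=K^{-3}\sum_{k\in\ZZ^3}\widehat\phi(k/K)\,e(k\cdot(qx-\gamma)).
\]
By~\eqref{eq:decay},
\begin{equation}\label{eq:first}
\int\phi_{q,K}\,d\mu_w=K^{-3}\Big(\widehat\phi(0)\int w+O(H^{100}K^2/q)\Big).
\end{equation}
This settles the convergence case. Indeed, we may replace $\psi(q)$ by
$\max\{\psi(q),q^{-2/5}\}$. By~\eqref{eq:first}, the set of $u\in D$ with
$\|qx(u)-\gamma\|<\psi(q)$ then has measure $\ll\psi(q)^3$, and the
Borel--Cantelli lemma applies.

For $1\le i\le9$, let $\Omega_i(H)$ be the set of $u\in U$ such that
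\begin{equation}\label{eq:generic}
|k\cdot x(u)+k_0|\ge iH^{-10}\quad\text{and}\quad|k\times\bn(u)|\ge iH^{-10}
\end{equation}
for all $k_0\in\ZZ$ and all $k\in\ZZ^3$ with $0<|k|\le H$. At each point of $D$,
the function $k\cdot x(u)$ has gradient or Hessian $\gg1$. So each of the
$O(H^4)$ relevant pairs $(k,k_0)$ excludes measure $O(H^{-5})$, and
$\lambda(D\setminus\Omega_9(H))\ll1/H$. For large $H$, a displacement of size
$O(H^{-12})$ takes a point of $\Omega_{i+1}(H)$ into $\Omega_i(H)$.

Call $w$ \emph{$H$-admissible} if $0\le w\le1$, \eqref{eq:deriv} holds, and
$\supp w\subset2D\cap\Omega_3(H)$. Let $K$ be large and $H=K^{10^{-6}}$.
Mollification at scale $H^{-12}$ provides $H$-admissible functions $w_K$ and
$\widetilde w_K$ such that
\[
\supp w_K\subset D,\qquad\int w_K\ge\tfrac12\lambda(D),\qquad
\widetilde w_K=1\ \text{ within distance $H^{-12}$ of }\supp w_K .
\]

\subsection{Reduction to a key lemma}

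\begin{lemma}\label{lem:key}
Let $R$ be large and $R^{1/100}\le K_1\le K_2\le R^{1/3}$. Put $P=K_1K_2$,
$\kappa=K_2/K_1$ and $H=K_2^{10^{-6}}$. Let $w$ be $H$-admissible, let $\chi$ be a
cutoff, and let $1\le T\le2R$ satisfy $\eps:=P^2T/R^2\le2$. For coefficients
$c_{k,l}\ll1$ define
\[
S_T(q,r)=\sum_{\substack{k,l\in\ZZ^3,\ k\times l\ne0\\|k|\le K_1,\ |l|\le K_2}}
c_{k,l}\,\chi\Big(\frac{qk+rl}T\Big)\,\widehat\mu_w(qk+rl).
\]
Then
\[
\sum_{\substack{q,r\in\NN\\ qK_1+rK_2\asymp R}}|S_T(q,r)|^2
\ll\kappa P^3\big((T/R)^2\eps^{c}+R^{-c}\big).
\]
If the sum is restricted to $q\le2r$, the factor $\kappa$ may be omitted.
\end{lemma}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:inhom}, assuming Lemma~\ref{lem:key}]
Suppose $\sum\psi(q)^3=\infty$. Truncate $\psi$ at a small constant, discard the
$q$ with $\psi(q)<q^{-1/3}/\log q$, and round down. We may then assume that on its
support $\psi(q)=1/K(q)$, where $K(q)$ is large, dyadic and at most
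$2q^{1/3}\log q$. These changes preserve divergence, and also monotonicity on the
support.

Below, $q$ and $r$ run over the support of $\psi$ in $(q_0,N]$, with $q_0$ large.
The symbol $o(1)$ refers to $q_0\to\infty$. Put
\[
\Psi=\sum_qK(q)^{-3},\qquad E_q=\{x:\|qx-\gamma\|<1/K(q)\},\qquad
Z(u)=\sum_qw_{K(q)}(u)\one_{E_q}(x(u)).
\]
By~\eqref{eq:first}, $\int Z\gg_*\lambda(D)\Psi$. We shall prove that, for
$\Psi\ge2$,
\begin{equation}\label{eq:second}
\int Z^2\ll_*\lambda(D)\Psi^2+O(\Psi\log\Psi).
\end{equation}
Cauchy--Schwarz then gives $\lambda\{Z>0\}\gg_*\lambda(D)$ for large $N$. As $q_0$
is arbitrarily large, $\{u\in D:x(u)\in W^\gamma(\psi)\}$ has measure
$\gg_*\lambda(D)$. Since $D$ is arbitrary, the Lebesgue density theorem yields
full measure.

\medskip\noindent\emph{Classes.}
For dyadic $Q$ and $K$, a \emph{class} is a non-empty set
$M=\{q\in(Q,2Q]:K(q)=K\}$. Consider two classes $M_1,M_2$, labelled so that
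$K_1\le K_2$. Put
\[
m_i=\frac{\#M_i}{K_i^3},\qquad L_i=\frac{Q_i}{K_i^3},\qquad R_i=Q_iK_i,\qquad
R=\max\{R_1,R_2\}.
\]
Then $m_i\le L_i$, $L_i\gg(\log Q_i)^{-3}$ and $K_i\le Q_i^{0.34}$. Let $P$,
$\kappa$, $H$ be as in Lemma~\ref{lem:key}, and let
$\nu=\mu_{\widetilde w_{K_2}}$. For $q\in M_1$ and $r\in M_2$, the contribution of
$(q,r)$ to $\int Z^2$ is at most
\[
I(q,r)=\lambda\{u\in\supp w_{K_2}:x(u)\in E_q\cap E_r\}.
\]

\medskip\noindent\emph{An overlap inequality.}
If $\gamma$ is rational, fix $B\in\NN$ with $B\gamma\in\ZZ^3$, and let $t$ be an
integer with $0\le t<\kappa$. Otherwise take $B=1$ and $t=0$. Put
$\tilde q=q+Btr$. On $E_q\cap E_r$ we have $\|\tilde qx-\gamma\|\le(1+B)/K_1$.
Also $\tilde qK_1\le(2+2B)R$.

Fix an even Schwartz function $\phi\ge0$ with $\phi\ge1$ on $[-3-3B,3+3B]^3$ and
with $\widehat\phi$ supported in the unit ball. Let $1\le\rho\le\sqrt R$ and
$T_0=R/\rho$, and let $\nu'$ be the convolution of $\nu$ with
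$T_0^3\phi(T_0\,\cdot)$. Consider the points $x(u)+(0,0,s)$, with $|s|\le1/R$ and
$u$ in the set defining $I(q,r)$. They fill a set of volume $2I(q,r)/R$. On this
set $\phi_{\tilde q,K_1}\phi_{r,K_2}\ge1$, and the density of $\nu'$ is
$\gg_*T_0$. Hence
\[
I(q,r)\ll_*\rho\int\phi_{\tilde q,K_1}\phi_{r,K_2}\,d\nu'.
\]
If $g_1,g_2$ are non-negative with means $\bar g_1,\bar g_2$, then
$g_1g_2\le(g_1-\bar g_1)(g_2-\bar g_2)+\bar g_2g_1+\bar g_1g_2$. In the last two
terms we enlarge $\widetilde w_{K_2}$ to a fixed smooth function between
$\one_{2D}$ and $\one_{3D}$, and argue as for~\eqref{eq:first}. This gives
\begin{equation}\label{eq:overlap}
I(q,r)\ll_*\rho P^{-3}\big(\lambda(D)+|\Sigma_\parallel|+|\Sigma_\times|\big).
\end{equation}
Here $\Sigma_\parallel$ and $\Sigma_\times$ are the parts with $k\times l=0$ and
$k\times l\neq0$ of
\[
\sum_{k,l\ne0}c_{k,l}\,\widehat\phi\Big(\frac{\tilde qk+rl}{T_0}\Big)\widehat\nu(\tilde qk+rl),
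\qquad
c_{k,l}=\widehat\phi\Big(\frac k{K_1}\Big)\widehat\phi\Big(\frac l{K_2}\Big)e(-(k+l)\cdot\gamma).
\]
We shall choose $\rho$ and $t$ according to the pair $(q,r)$. Our choice will
always satisfy
\begin{equation}\label{eq:rho}
\rho\ll\min\{q'r',P\}^{1/4}.
\end{equation}

\medskip\noindent\emph{Parallel frequencies.}
Write $\tilde qk+rl=qk+r\tilde l$, where $\tilde l=l+Btk\ll K_2$. Terms with
$\tilde l=0$ occur only if $t\ne0$, and they contribute
\begin{equation}\label{eq:lzero}
\ll H^{100}K_1^2/q
\end{equation}
to $\Sigma_\parallel$. In the other terms $(k,\tilde l)=(iz,-jz)$, where $i\ge1$
and $j\ne0$ are coprime, $z\in\ZZ^3$, and $0<|z|^2\ll P/(i|j|)$. The frequency is
$(qi-rj)z$, which vanishes only for $(i,j)=(r',q')$. By~\eqref{eq:decay}
and~\eqref{eq:rho}, these terms contribute to~\eqref{eq:overlap} at most a
constant times
\[
P^{-3/2}(q'r')^{-5/4}+H^{100}P^{-7/4}\sum_{\substack{1\le i,|j|\ll P\\ qi\ne rj}}\frac1{i|j|\,|qi-rj|}.
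\]
We sum this over all pairs $(q,r)$ from all classes. The first term gives
$O(\Psi)$, because $P^{-3/2}\le K(q)^{-3}+K(r)^{-3}$. For the second, fix $K_1$,
$K_2$, $i$ and $j$. There are at most $K_1^3\Psi$ values of $q$ and at most
$K_2^3\Psi$ values of $r$. For fixed $q$ the integers $qi-rj$ are distinct. So
$\sum_{q,r}|qi-rj|^{-1}\ll P^{3/2}\Psi\log(P\Psi)$, and the second term gives
\[
\ll\sum_{K_1,K_2}H^{100}P^{-1/4}(\log P)^2\,\Psi\log(P\Psi)\ll\Psi\log\Psi .
\]
It remains to treat the term $\rho P^{-3}\lambda(D)$, the terms~\eqref{eq:lzero},
and $\Sigma_\times$.

\medskip\noindent\emph{Case 1: $K_1\le Q_2^{1/10}$ or $K_2\le Q_1^{1/10}$.}
Take $\rho=1$ and $t=0$. For fixed $k$, the points $qk+rl$ are $r$-separated.
Taking the cross product with $k$ shows that they have length at least $r/K_1$
when $k\times l\ne0$. Thus $\Sigma_\times\ll H^{100}K_1^3(K_2^2+K_1)/Q_2$. The
same holds with the indices exchanged, so $\Sigma_\times=o(1)$. The remaining
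terms therefore contribute $\ll_*\lambda(D)m_1m_2$.

\medskip\noindent\emph{Case 2: $K_1>Q_2^{1/10}$ and $K_2>Q_1^{1/10}$.}
Now $K_1>K_2^{1/4}>Q_1^{1/40}$, so $R^{1/100}\le K_1\le K_2\le R^{1/3}$. Put
\[
\fd=\max\Big\{\frac{L_1}{L_2},\frac{L_2}{L_1},\frac{R_1}{R_2},\frac{R_2}{R_1}\Big\}\ll R^2,
\qquad\rho_0=\max\Big\{1,\ \fd^{1/4}\frac{P^2}R\Big\}.
\]
From $L_1L_2=R_1R_2/P^4$ we get $P^2/R\le\fd^{-1/2}/\min\{L_1,L_2\}$. Hence
\begin{equation}\label{eq:rho0}
\rho_0\ll(\log R)^3,\qquad\rho_0m_1m_2\le m_1m_2+\fd^{-1/4}(m_1+m_2).
\end{equation}
In particular, $\rho_0$ times~\eqref{eq:lzero} is $o(1)$.

For the pairs with $q'r'\le\rho_0^4$, take $\rho=1$ and $t=0$. Let $d=\gcd(q,r)$,
so that $d\ge\rho_0^{-4}\max\{Q_1,Q_2\}$. The frequencies in $\Sigma_\times$ are
non-zero points of $d\ZZ^3$ of size $O(R)$, and each occurs $O(K_1^3)$ times.
Therefore
\[
P^{-3}\Sigma_\times\ll K_2^{-3}H^{100}R^2d^{-3}\ll K_2^{-3}R^{-1/5}.
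\]
Each $r$ belongs to at most $\rho_0^8$ such pairs, so their total is
$\ll R^{-1/6}m_2$.

For all other pairs take $\rho=\rho_0$; then~\eqref{eq:rho} holds. A dyadic
partition of unity writes $\Sigma_\times=\sum_{T\le2T_0}S_T(\tilde q,r)$, with
$S_T$ as in Lemma~\ref{lem:key} and $\eps\le2\fd^{-1/4}$.

In the setting of Theorem~\ref{thm:inhom}, take $t=0$. Either $\kappa=1$, or
$q<r$ throughout $M_1\times M_2$. So Lemma~\ref{lem:key} applies without the
factor $\kappa$, and Cauchy--Schwarz gives
\begin{equation}\label{eq:bilinear}
P^{-3}\sum_{q\in M_1}\sum_{r\in M_2}|S_T(\tilde q,r)|\ll(m_1+m_2)\big((T/R)\fd^{-c}+R^{-c}\big).
\end{equation}

In the setting of Theorem~\ref{thm:main}, we average~\eqref{eq:overlap} over
$0\le t<\kappa$. Consider the equation $q_1+Bt_1r=q_2+Bt_2r$, with
$q_1,q_2\in M_1$ and $r\in M_2$. If $t_1\ne t_2$, then $r$ is determined by the
other variables. So the number of solutions is at most
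\[
\kappa\,\#M_1\,\#M_2+\kappa^2(\#M_1)^2\le\kappa P^3(m_1+m_2)^2 .
\]
The averaged weights of the pairs $(\tilde q,r)$ thus have square sum at most
$\kappa^{-1}P^3(m_1+m_2)^2$. By Cauchy--Schwarz and Lemma~\ref{lem:key},
\eqref{eq:bilinear} holds on average over $t$.

Multiply~\eqref{eq:bilinear} by $\rho_0$, sum over dyadic $T\le2R/\rho_0$, and
use~\eqref{eq:rho0}. The remaining terms in Case~2 contribute
\[
\ll_*\lambda(D)m_1m_2+O\big(\fd^{-c}(m_1+m_2)\big).
\]
A class is determined by the dyadic numbers $L_i$ and $R_i$. So with either class
fixed, the sum of $\fd^{-c}$ over the other is $O(1)$. Summing over all pairs of
classes proves~\eqref{eq:second}.
\end{proof}

\section{Lattice estimates and tangent plane bounds}

Write points of $\RR^7$ as $p=(\xi,\xi',j)\in\RR^3\times\RR^3\times\RR$, and put
\[
\pi p=(\xi,\xi'),\qquad\Phi(p)=F(\xi)-F(\xi')-j .
\]
We also order the coordinates as $p=(p_1,p',j)$, with $p_1=\xi_3$ and
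$p'\in\RR^5$, and we put $\omega(p)=p'/p_1$. We consider only those
$\omega\in\RR^5$ for which $(1,\omega)$ represents $(\bn(u),\tau\bn(u'))$ with
$u,u'\in U$ and $\tau>0$. Then $(u,u',\tau)$ are smooth coordinates for $\omega$.
Throughout this section $\cK$ is an arbitrary compact set of such $\omega$, and
constants may depend on it.

The cone $\Phi=0$ is given by $j=p_1G(\omega(p))$, where
$G(\omega)=F(\bn(u))-F(\tau\bn(u'))$. The Hessian $G''$ has rank $4$ everywhere.
The tangent hyperplane at $\omega$ is the kernel of
\[
\ell_\omega(p)=j-\xi\cdot x(u)+\xi'\cdot x(u')=j-p_1G(\omega)-\nabla G(\omega)\cdot(p'-p_1\omega).
\]
For $X\ge1$ we define a unimodular lattice by
\[
g_{X,\omega}\,p=\big(p_1/X,\ p'-p_1\omega,\ X\ell_\omega(p)\big),\qquad
\Lambda_X(\omega)=g_{X,\omega}\ZZ^7 .
\]
Let $\fm_1\le\dots\le\fm_7$ be its successive minima, and let
$h=\max\{1/\fm_1,\fm_7\}$. Then $h\ll X$. Let $1/\alpha_i$ be the least covolume
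of a sublattice of rank $i$, with $\alpha_0=\alpha_7=1$. By Minkowski's second
theorem,
\begin{equation}\label{eq:alpha}
\alpha_i\asymp(\fm_1\cdots\fm_i)^{-1}\ll h^{\min\{i,7-i\}}.
\end{equation}

\subsection{Short vectors}

Fix a compact set $U_1\subset U$. For $v=(v_*,v_3)\in\ZZ^2\times\ZZ$ with
$v_*/q\in U_1$, put $d_q(v)=v_3-qf(v_*/q)$. Let $N(q,\delta)$ count those $v$ with
$|d_q(v)|\le\delta$. Huang's theorem~\cite{Hua} for compact surfaces of
non-vanishing Gaussian curvature states that
\[
\sum_{q\le J}N(q,\delta)\ll\delta J^3+J^2\exp(C\sqrt{\log J}).
\]
For $\delta\ge1/2$ this is trivial.

\begin{lemma}\label{lem:count}
For $J\ge1$ and $\delta>0$,
\begin{gather}
\sum_{q\le J}N(q,\delta)^2\ll\delta^2J^5+\delta J^{9/2}+J^{18/5},\label{eq:N2}\\
\#\{p\in\ZZ^7:\ |\pi p|\le J,\ \omega(p)\in\cK,\ |\Phi(p)|\le\delta\}\ll\delta J^6+J^{24/5}.\label{eq:cone}
\end{gather}
\end{lemma}

\begin{proof}
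We may assume that $\delta$ is small. The points counted by $N(q,\delta)$ give
disjoint discs of radius $\delta/q$ on which $\|qx(u)\|\ll\delta$. So
\eqref{eq:first}, with $\gamma=0$, gives $N(q,\delta)\ll\delta q^2+q/\delta$. By
monotonicity in $\delta$, $N(q,\delta)\ll\delta q^2+q^{3/2}$. Multiplying by
Huang's bound proves~\eqref{eq:N2}.

For~\eqref{eq:cone} it suffices to count the points with $|\pi p|\asymp J$, and we
may assume $\delta\ge J^{-6/5}$. Let
$s(q)=\sum_{\xi\in\ZZ^3}W(\xi/J)e(qF(\xi))$ for a suitable smooth $W\ge0$ of
compact support in $\cC$. The Fej\'er kernel bounds the count by
\[
\ll\delta J^6+\delta\sum_{1\le q\le1/\delta}|s(q)|^2 .
\]
Apply Poisson summation to $s(q)$, with dual variable $v$, and write
$\xi=Jt(y,1)$. The phase is $Jt(qF(y,1)-v_*\cdot y-v_3)$. If $U_1$ is large
enough, the terms with $v_*/q\notin U_1$ contribute $O(1)$ by non-stationary
phase. For the other terms there is a non-degenerate critical point in $y$, with
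critical value $-Jt\,d_q(v)$. Stationary phase in $y$ and integration by parts in
$t$ give
\[
s(q)\ll1+\frac{J^2}q\sum_v(1+J|d_q(v)|)^{-10}.
\]
By~\eqref{eq:N2}, applied on dyadic ranges of $q$ and of $1+J|d_q(v)|$,
\[
\delta\sum_{1\le q\le1/\delta}|s(q)|^2\ll J^2\delta^{-2}+J^3\delta^{-3/2}+J^4\delta^{-3/5}\ll J^{24/5}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:short}
For $X,Y\ge1$ we have $\lambda\{\omega\in\cK:h\ge Y\}\ll Y^{-7}+X^{-1/5}$.
\end{lemma}

\begin{proof}
We may assume that $Y$ is large. By transference, either $\Lambda_X(\omega)$ or
its dual has a non-zero vector of length at most $\delta$, where
$\delta\asymp1/Y$.

\emph{The lattice itself.} Suppose $|g_{X,\omega}p|\le\delta$ with
$p\in\ZZ^7\setminus\{0\}$. Then $p_1\ne0$, so $|p_1|\asymp J$ for a dyadic $J$
with $1\le J\le\delta X$. Also $|\omega-\omega(p)|\ll\delta/J$. Taylor's theorem
gives $\ell_\omega(p)=-\Phi(p)+O(\delta^2/J)$, whence $\Phi(p)\ll\delta^2/J$.

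As a function of $\omega$, $\ell_\omega(p)$ has Hessian $p_1G''+O(\delta)$. So its
second derivative in some direction is $\gg J$. The condition
$|\ell_\omega(p)|\le\delta/X$ therefore confines $\omega$ to a set of measure
$\ll(\delta/J)^5(J/\delta X)^{1/2}$. By~\eqref{eq:cone}, the total measure is
\[
\ll\sum_{J\le\delta X}\Big(\frac\delta J\Big)^5\Big(\frac J{\delta X}\Big)^{1/2}\big(\delta^2J^5+J^{24/5}\big)\ll\delta^7+X^{-1/5}.
\]

\emph{The dual lattice.} A dual vector comes from an integer linear form
\[
qj-v\cdot\xi+v'\cdot\xi'=q\,\ell_\omega(p)-y\cdot\xi+y'\cdot\xi',\qquad
y=v-qx(u),\quad y'=v'-qx(u').
\]
If it has length at most $\delta$, then
\begin{equation}\label{eq:dual}
|q|\le\delta X,\qquad y,y'\ll\delta,\qquad|y\cdot\bn(u)-\tau\,y'\cdot\bn(u')|\le\delta/X .
\end{equation}
Thus $q\ne0$, and we may take $q\asymp J$ with $1\le J\le\delta X$ dyadic. Given
$(q,v,v')$, the points $u$ and $u'$ lie in discs of radius $O(\delta/J)$. There
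$y\cdot\bn(u)=d_q(v)+O(\delta^2/J)$, and this function of $u$ has Hessian
$qf''+O(\delta)$. The same holds for $y'\cdot\bn(u')$. Put
$\sigma=\max\{|d_q(v)|,|d_q(v')|\}\ll\delta$.

Suppose $\sigma\le C\delta^2/J$. The Hessian in $u$ shows that~\eqref{eq:dual}
holds on a set of measure $\ll(\delta/J)^4(J/\delta X)^{1/2}$. By~\eqref{eq:N2}
there are $O(J^{18/5})$ such triples. Summing over $J$ gives $O(X^{-2/5})$.

Suppose $\sigma>C\delta^2/J$. For given $u$ and $u'$, the last condition
in~\eqref{eq:dual} confines $\tau$ to a set of measure $\ll\delta/(X\sigma)$.
By~\eqref{eq:N2}, summing over dyadic $\sigma$ and $J$ gives
\[
\ll\sum_{J\le\delta X}\ \sum_{\delta^2/J\ll\sigma\ll\delta}\frac{\delta^5}{J^4X\sigma}\big(\sigma^2J^5+\sigma J^{9/2}+J^{18/5}\big)\ll\delta^7+X^{-2/5}.\qedhere
\]
\end{proof}

\subsection{Deep excursions into the cusp}

The sequence
\[
(\vartheta_0,\dots,\vartheta_7)=(0,\ 0.2,\ 0.32,\ 0.42,\ 0.5,\ 0.38,\ 0.25,\ 0)
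\]
is strictly concave. The \emph{height} of a sublattice of $\ZZ^7$ is its
covolume. Given $H_0$, let $1/\beta_i$ be the least covolume of $g_{X,\omega}V$,
taken over the primitive sublattices $V\subset\ZZ^7$ of rank $i$ and of height
greater than $H_0$. Put
\[
\Theta=\max\{1,\alpha_1^{1/\vartheta_1},\dots,\alpha_6^{1/\vartheta_6}\},\qquad
\Theta^*=\max\{\beta_1^5,\ \beta_4^2,\ \beta_6^4,\ \beta_1^4\beta_6\}.
\]

\begin{lemma}\label{lem:margulis}
There is an absolute $c>0$ such that, for every $\eta>0$ and all $H_0$ large in
terms of $\eta$,
\[
\int_\cK\Theta\,d\omega\ll_\eta X^\eta,\qquad
\int_\cK\Theta^*\,\one_{\Theta^*>H_0^{1/6}}\,d\omega\ll_\eta X^\eta H_0^{-c}.
\]
\end{lemma}

\begin{proof}
Let $s$ be a large constant and $X\ge s$. Let $y\in\RR^5$ with $|y|\le1$. Taylor's
theorem gives $g_{sX,\omega+y/X}=d_sn_y\,g_{X,\omega}$, where
$d_s=\operatorname{diag}(1/s,1,\dots,1,s)$ and $n_y$ is a linear map of the form
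\[
n_y(z_1,z',z_7)=\big(z_1,\ z'-z_1y,\ z_7-(G''(\omega)y+O(1/X))\cdot z'+O(1)z_1\big).
\]
In this proof, constants are independent of $s$ unless marked otherwise.

\emph{One sublattice.} Put $(c_1,\dots,c_6)=(5,4,3,2,3,4)$. We claim that for each
decomposable $v\in\bigwedge^i\RR^7$ there is an affine subspace
$\mathcal A\subset\RR^5$ of codimension $c_i$ with
\begin{equation}\label{eq:local}
|d_sn_yv|\gg\big(1/s+\dist(y,\mathcal A)\big)|v|\qquad(|y|\le1).
\end{equation}
Take $|v|=1$. Write $v=v_-+v_0+v_+$ according to the eigenvalues $1/s$, $1$, $s$
of $d_s$. Then $v_-=e_1\wedge v'$, with $v'\in\bigwedge^{i-1}\RR^5$ decomposable,
and $(n_yv)_-=v_-$. If $|v'|$ is below a small constant, then $|d_sn_yv|\gg1$, and
any $\mathcal A$ through the origin will do. Otherwise $|d_sn_yv|\gg1/s$, and
\[
(n_yv)_0=v_0-y\wedge v'\pm e_1\wedge(\iota_{G''y}v')\wedge e_7+O(1/X),
\]
where $\iota$ denotes contraction. The kernel of the linear part in $y$ is the
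radical of the restriction of $G''$ to the $(i-1)$-dimensional span of $v'$. As
$G''$ has rank $4$ on $\RR^5$, this radical has dimension at most
$\min\{i-1,7-i\}$. So the linear part has rank at least $c_i$. By compactness its
$c_i$th singular value is $\gg1$, and~\eqref{eq:local} follows.

Let $\mathbb E$ denote the average over $|y|\le1$. By~\eqref{eq:local},
\begin{equation}\label{eq:one}
\mathbb E|d_sn_yv|^{-b}\ll(\log s)|v|^{-b}\qquad(0<b\le c_i).
\end{equation}
This applies with $b=1/\vartheta_i$. For $v\in\RR^7$ and
$\tilde v\in\bigwedge^6\RR^7$ we also have
\begin{equation}\label{eq:two}
\mathbb E|d_sn_yv|^{-4}|d_sn_y\tilde v|^{-1}\ll(\log s)|v|^{-4}|\tilde v|^{-1}.
\end{equation}
Indeed, the two affine subspaces are a point and a line. Integrating first in the
direction of the line lowers the exponent $4$ to $3$. H\"older's inequality in the
other four variables then gives~\eqref{eq:two}.

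\emph{The system of inequalities.} We follow~\cite{EMM}. The maps $d_sn_y$ distort
covolumes by at most a factor $C_s$. Take a sublattice that attains $\alpha_i$, or
$\beta_i$. If every competing primitive sublattice has covolume more than $C_s^2$
times as large, then the same sublattice is extremal after the step, for every
$y$.

Otherwise we use the inequality
$\covol(V\cap V')\covol(V+V')\le\covol V\,\covol V'$. It shows that the value
after the step is
\[
\ll_s\max_{j\ge1}(\alpha_{i-j}\alpha_{i+j})^{1/2}\le\Theta^{(\vartheta_{i-1}+\vartheta_{i+1})/2}\le\Theta^{0.99\vartheta_i}.
\]
If this happens for one of the factors of $\beta_1^4\beta_6$, then the product
after the step is $\ll_s\Theta^{0.89}$ or $\ll_s\Theta^{0.99}$. With
\eqref{eq:one} and~\eqref{eq:two} we obtain, for both $\Gamma=\Theta$ and
$\Gamma=\Theta^*$,
\begin{equation}\label{eq:step}
\mathbb E\,\Gamma(sX,\omega+y/X)\le C(\log s)\,\Gamma(X,\omega)+C_s\,\Theta(X,\omega)^{0.99}.
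\end{equation}

\emph{Iteration.} Bounded $X$ is trivial. Write $X=X_N$, where $X_m=s^mX_0$ and
$s\le X_0<s^2$. Let $\cK_m$ be the $2/X_m$-neighbourhood of $\cK$. For $s$ large
these sets lie in one fixed compact set of allowed $\omega$. By Fubini's theorem,
\[
\int_{\cK_{m+1}}\Gamma(X_{m+1},\omega)\,d\omega\le\int_{\cK_m}\mathbb E\,\Gamma(sX_m,\omega+y/X_m)\,d\omega .
\]
Since $C_s\Theta^{0.99}\le\Theta+O_s(1)$, iterating~\eqref{eq:step} gives
$\int_{\cK_m}\Theta(X_m,\omega)\,d\omega\ll_s(C\log s)^m$. For $s$ large this is
$\ll X^{\eta/2}$, which proves the first assertion.

Put $Y=H_0^{1/6}$. Let $I_m$ be the integral of $\Theta^*\one_{\Theta^*>Y}$ over
$\cK_m$ at scale $X_m$. If $\Theta^*>Y$ after a step, then the step started in
\[
\cE_m=\{\omega\in\cK_m:\Theta^*(X_m,\omega)>Y/C_s\}.
\]
We have $\beta_i\ll X_m/H_0$. So $I_0=0$, and $\cE_m$ is empty unless $X_m>H_0$.
By~\eqref{eq:alpha} we have $\Theta^*\ll h^6$. Lemma~\ref{lem:short} therefore
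gives $\lambda(\cE_m)\ll_sY^{-7/6}+H_0^{-1/5}\ll Y^{-7/6}$. Integrating
\eqref{eq:step} over $\cE_m$ and using H\"older's inequality, we get
\[
I_{m+1}\le C(\log s)I_m+O_s\big(Y\lambda(\cE_m)+X^{\eta/2}\lambda(\cE_m)^{1/100}\big).
\]
Hence $I_N\ll X^\eta Y^{-1/100}$.
\end{proof}

\subsection{Planes of bounded covolume}

Define
\[
\Xi=\log(2h)\,\min\big\{h^6,\ \Theta^{0.98}+\alpha_1^5+\alpha_4^2+\alpha_1^4\alpha_6\big\}.
\]

\begin{lemma}\label{lem:Xi}
For $A\ge1$, the lattice $\Lambda_X(\omega)$ has $O(A^{14}\Xi)$ sublattices of
rank two, not necessarily primitive, with covolume at most $A$.
\end{lemma}

\begin{proof}
Let $\mathcal N(b)$ count the lattice points of length at most $b$. Then
$\mathcal N(b)\asymp b^i\alpha_i$, where $i$ is the number of minima not exceeding
$b$.

Consider the sublattices whose shortest vector $v_1$ has length in $(b/2,b]$, with
$b\le1$ dyadic. Each has $\gg b^{-2}$ bases $(v_1,v_2)$ with $|v_2|\ll A/b$. So
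they number $\ll A^7b^2\mathcal N(b)\mathcal N(1/b)$. The sublattices with
$|v_1|>1$ number $\ll A^{14}\mathcal N(1)^2$.

There are $O(\log2h)$ relevant values of $b$, namely $b=1$ and those with
$\fm_1\le b<1$. For each of them,
\[
b^2\mathcal N(b)\mathcal N(1/b)\asymp b^{2+i-j}\alpha_i\alpha_j
\]
for some $i\le j$. Either $i=j=0$, or $b\ge\fm_i$. By~\eqref{eq:alpha}, this
quantity is $\ll h^6$ if $j\le i+2$, and it is $\ll h^{j-i-2}h^ih^{7-j}=h^5$
otherwise.

Since $\fm_i\gg\alpha_i^{-1/i}$, it is also
$\ll\alpha_i^{\max\{1,(j-2)/i\}}\alpha_j$ when $i\geq1$. The pairs $(i,j)=(1,7)$,
$(4,4)$ and $(1,6)$ give the three explicit terms in $\Xi$. For every other pair,
direct inspection shows that
$\max\{1,(j-2)/i\}\vartheta_i+\vartheta_j\le0.98$, with equality at $(1,5)$.
\end{proof}

\begin{lemma}\label{lem:tail}
Suppose $X^{10^{-8}}\le H\le X^{1/1000}$. Let $\cK^\circ$ be the set of
$\omega\in\cK$ with $u,u'\in\Omega_1(H)$. Then, for $Y\ge1$,
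\[
\int_{\cK^\circ}\Xi\,\one_{h\ge Y}\,d\omega\ll Y^{-1/2}+X^{-c}.
\]
In particular $\int_{\cK^\circ}\Xi\,d\omega\ll1$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:short} and the bound $\Xi\ll h^{13/2}$, the range
$Y\le h\le X^{1/35}$ contributes $O(Y^{-1/2})$. The set $\cE\subset\cK^\circ$ on
which $h>X^{1/35}$ has measure $\ll X^{-1/5}$.

Take $H_0=H^{1/5}$ and $\omega\in\cK^\circ$. Let $V\subset\ZZ^7$ have rank $1$,
$4$ or $6$ and height at most $H_0$. We claim that
$\covol(g_{X,\omega}V)\gg H^{-11}$.

Suppose first that $V=\ZZ p$. If $\pi p=0$, then $|\ell_\omega(p)|\ge1$. Otherwise
the second condition in~\eqref{eq:generic} gives $|p'-p_1\omega|\gg H^{-10}$.

Suppose next that $V$ has rank at least $4$. It has a basis of vectors of length
$\ll H_0$. By Cramer's rule, it contains a non-zero $p=(0,\xi',j)$ with
$|p|\ll H_0^4$. By the first condition in~\eqref{eq:generic},
$|\ell_\omega(p)|=|j+\xi'\cdot x(u')|\ge H^{-10}$. So the last coordinate has norm
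$\gg H^{-11}$ as a linear form on the span of $g_{1,\omega}V$. The multivector of
$g_{1,\omega}V$ has norm $\gg1$, so its part involving $e_7$ has norm
$\gg H^{-11}$. This part is not contracted by $d_X$, which proves the claim.

Thus $\alpha_i\ll\beta_i+H^{11}$ for $i=1,4,6$. On $\cK^\circ$ it follows that
$\Xi\ll(\log 2X)(\Theta^{0.98}+\Theta^*+H^{60})$. By Lemma~\ref{lem:margulis} and
H\"older's inequality,
\[
\int_\cE\Xi\,d\omega\ll_\eta X^{2\eta}\big(X^{-1/250}+H_0^{-c}+H^{60}X^{-1/5}\big).
\]
This is $\ll X^{-c}$ if $\eta$ is small enough.
\end{proof}

\subsection{Nearly tangent planes}

Let $\Pi\subset\ZZ^7$ be a sublattice of rank two such that $\pi\Pi$ also has rank
two, and let $\Delta(\Pi)=\covol(\pi\Pi)$. Give the real span of $\Pi$ the
Euclidean norm $|\pi p|$. For a unit vector $p$ in this plane, let $p^\perp$ be a
unit vector orthogonal to it. For $A\ge1$ and $0<\eps\le2$, let $\sigma(\Pi)$ be
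the arc length of the set of unit vectors $p$ such that $\omega(p)\in\cK$ has
$u,u'\in\Omega_2(H)$ and
\begin{equation}\label{eq:tangent}
|\Phi(p)|\le A\eps X^{-2},\qquad|\nabla\Phi(p)\cdot p^\perp|\le AX^{-1}.
\end{equation}

\begin{proposition}\label{prop:planes}
We always have $\sum_{X\le\Delta(\Pi)<2X}\sigma(\Pi)\ll A^CX^{11}$. If
$X^{10^{-8}}\le H\le X^{1/1000}$, then
\[
\sum_{X\le\Delta(\Pi)<2X}\sigma(\Pi)\ll A^CX^4(\eps^c+X^{-c}).
\]
\end{proposition}

\begin{proof}
Let $\sigma(\Pi,\omega)$ be the measure of those $p$ counted by $\sigma(\Pi)$ for
which $|\omega(p)-\omega|\le c/X$. Then $\sigma(\Pi,\omega)\ll1/X$ and
$\sigma(\Pi)\asymp X^5\int\sigma(\Pi,\omega)\,d\omega$. We apply the preceding
lemmas on a slightly larger compact set.

For such $p$, Taylor's theorem and~\eqref{eq:tangent} give
$\ell_\omega(p)\ll AX^{-2}$ and $\ell_\omega(p^\perp)\ll AX^{-1}$. Hence
\begin{equation}\label{eq:frame}
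|g_{X,\omega}(Xp)|\ll A,\qquad|g_{X,\omega}\,p^\perp|\ll A .
\end{equation}
So $g_{X,\omega}\Pi$ has covolume $\ll A^2$. By Lemma~\ref{lem:Xi}, at most
$O(A^{28}\Xi)$ lattices $\Pi$ have $\sigma(\Pi,\omega)>0$. Since $\Xi\ll X^7$,
this proves the first assertion.

For the second we may assume that $X$ is large. Then only $\omega\in\cK^\circ$
occur. Put $Y=\max\{1,(\eps+X^{-1/5})^{-1/20}\}$. By Lemma~\ref{lem:tail}, the
pairs $(\Pi,\omega)$ with $h\ge Y$ or with $\sigma(\Pi,\omega)\le1/(YX)$
contribute
\[
\ll A^{28}X^4(Y^{-1/2}+X^{-c}).
\]
Let $\cE$ be the set of $\omega$ with $h<Y$ for which some $\Pi$ has
$\sigma(\Pi,\omega)>1/(YX)$. The remaining contribution is
$\ll A^{28}X^4Y^7\lambda(\cE)$.

Take $\omega\in\cE$, such a $\Pi$, and one of its vectors $p$. For $s\ll1$, the
function $\Phi(p+sp^\perp/X)$ is a quadratic polynomial in $s$ up to $O(X^{-3})$.
It is $\ll A\eps X^{-2}$ on a set of $s\ll1$ of measure $\gg1/Y$. Lagrange
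interpolation at three points of this set, with mutual distances $\gg1/Y$, gives
\[
\Phi(p+sp^\perp/X)\ll AY^2(\eps+X^{-1})X^{-2}\qquad(|s|\le1).
\]
In the basis $(Xp,p^\perp)$, the lattice $\Pi$ has covolume $\asymp1$. By
\eqref{eq:frame} and $h<Y$, its non-zero vectors have coordinate length
$\gg1/(AY)$. So its covering radius in these coordinates is $\ll AY$. Hence $\Pi$
contains a point $v=b_1Xp+b_2p^\perp$ with $b_1\asymp AY$ and $|b_2|\le b_1$. This
point of $\ZZ^7$ satisfies
\[
|\pi v|\ll AYX,\qquad\Phi(v)\ll A^2Y^3(\eps+X^{-1})X^{-1},\qquad|\omega(v)-\omega|\ll1/X .
\]
By~\eqref{eq:cone} there are $\ll A^8Y^9X^5(\eps+X^{-1/5})$ such points. Each
accounts for a set of $\omega$ of measure $O(X^{-5})$. Therefore
$\lambda(\cE)\ll A^8Y^{-11}$, and the proposition follows.
\end{proof}

\section{Proof of Lemma~\ref{lem:key}}

Put $\eta=T/R$ and $X=P\eta$, so that $\eps=X^2/T$. If $k\times l\ne0$, then
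$|qk+rl|\ge\max\{r/K_1,q/K_2\}\gg R/P$. We may therefore assume that $X\gg1$ and
$T\gg R^{1/3}$.

Insert~\eqref{eq:sp}; the error term is negligible. By the triangle inequality we
may also assume that $a$ is supported in one of the two half-cones $\pm\xi_3>0$.
Let $\mathcal V$ be the resulting mean square.

\subsection{Poisson summation}

Write $(qK_1/R,\,rK_2/R)=(t\cos\theta,\,t\sin\theta)$. Majorize the range of
summation by a smooth non-negative weight $W_1(t)W_2(\theta)$, with $W_1$
supported in $t\asymp1$. In general we take $W_2=1$. In the \emph{restricted case}
$q\le2r$, we take $W_2$ supported in $|\cot\theta|\le3/\kappa$, with
$W_2^{(m)}\ll_m\kappa^m$.

Expand the square, with frequencies $(k,l)$ and $(k',l')$. Apply Poisson summation
in $(q,r)\in\ZZ^2$, with dual variables $(j_1,j_2)$. Put
\[
\bk=(k,k',j_1),\qquad\bl=(l,l',j_2),\qquad
y(\theta)=\frac{\cos\theta}{K_1}\,\bk+\frac{\sin\theta}{K_2}\,\bl,\qquad
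g(\theta)=\Phi(y(\theta)),
\]
and write $\pi y=(\xi,\xi')$. Since $R^2/(PT^2)=P/X^2$, we obtain
\[
\mathcal V\ll\frac P{X^2}\sum_{\bk,\bl}\Big|\iint W_1(t)W_2(\theta)\,
a\Big(\frac{t\xi(\theta)}\eta\Big)\overline{a\Big(\frac{t\xi'(\theta)}\eta\Big)}\,
e(Rt\,g(\theta))\,t\,dt\,d\theta\Big| .
\]

Cut the $\theta$-integral smoothly into windows of length $\delta=\eta/\sqrt T$.
Note that $\delta\kappa\ll1$ and $\delta H^{12}/\eta\ll1$. On a window that meets
the support of the integrand at $\theta_0$, put $\theta=\theta_0+\delta s$. The
amplitude then has bounded derivatives in $(t,s)$.

On the window we have $|\pi y|\asymp\eta$ and $|\pi\dot y|\ll1$, and
$\ddot y=-y$. Hence
\[
g^{(m)}\ll_m\eta^{1-m}+|g(\theta_0)|+|g'(\theta_0)|\qquad(m\ge2).
\]
Put $\Upsilon(\theta)=1+R|g(\theta)|+\sqrt T\,|g'(\theta)|$. As
$R\delta=\sqrt T$, we have
\[
Rg(\theta_0+\delta s)=Rg(\theta_0)+\sqrt T\,g'(\theta_0)s+O(1+\delta\Upsilon(\theta_0)),
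\]
with the same bound for each derivative of the remainder. So if
$\Upsilon(\theta_0)$ is large, the phase has gradient $\gg\Upsilon(\theta_0)$ in
$(t,s)$, and each of its derivatives is $\ll\Upsilon(\theta_0)$. Integration by
parts bounds the contribution of the window by $O_N(\delta\Upsilon(\theta_0)^{-N})$
for any $N$. Also $\Upsilon\ll\Upsilon(\theta_0)$ on the window.

Across a window, $u(\xi)$ and $u(\xi')$ move by $O(T^{-1/2})$, so they stay in
$\Omega_2(H)$. We conclude that
\begin{equation}\label{eq:V}
\mathcal V\ll_N\frac P{X^2}\sum_{A\ge1\text{ dyadic}}A^{-N}\sum_{\bk,\bl}\lambda\big(\Gamma_A(\bk,\bl)\big).
\end{equation}
Here $\Gamma_A(\bk,\bl)$ is the set of $\theta$ such that $\Upsilon(\theta)\le A$,
$|\pi y(\theta)|\asymp\eta$, and $\omega(y(\theta))$ lies in a fixed compact set
$\cK$ and has $u,u'\in\Omega_2(H)$. In the restricted case we also require
$\cot\theta\ll1/\kappa$.

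\subsection{Grouping by planes}

Let $\Pi=\ZZ\bk+\ZZ\bl$ and $\Delta=\Delta(\Pi)$. Since $k\times l\ne0$, the
lattice $\pi\Pi$ has rank two and $\Delta\ge1$. For $\theta\in\Gamma_A(\bk,\bl)$,
\[
\Delta=P\,|\pi y\wedge\pi\dot y|\ll P\eta=X .
\]
Put $p=y/|\pi y|$. Then $\dot y=b_1p+b_2p^\perp$, with $b_1\ll1$ and
$|b_2|\asymp\Delta/X$. We have $g'=\nabla\Phi(p)\cdot\dot y$ and
$\nabla\Phi(p)\cdot p=\Phi(p)$. So the bound $\Upsilon\le A$ gives
\[
\Phi(p)\ll\frac AT\ll\frac{A\eps}{\Delta^2},\qquad
\nabla\Phi(p)\cdot p^\perp\ll\frac A{\sqrt T}\cdot\frac X\Delta\ll\frac A\Delta .
\]
Thus $p$ is counted by $\sigma(\Pi)$, with $CA$ in place of $A$ and with the dyadic
number $X_1\in(\Delta/2,\Delta]$ in place of $X$. The map $\theta\mapsto p$ is
injective, and on $\Gamma_A(\bk,\bl)$ its speed is $\asymp\Delta/(P\eta^2)$.

We claim that a given pair $(\Pi,p)$ arises from $O(\kappa P/\Delta)$ bases
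$(\bk,\bl)$, and from $O(P/\Delta)$ bases in the restricted case. The planar
lattice $\pi\Pi$ has $\ll1+b^2/\Delta$ primitive vectors of length at most $b$. If
$|\pi\bk|\asymp b$, then $\Delta/K_2\ll b\ll K_1$, and there are $\ll K_2/b$
choices for $\bl$. Summing over dyadic $b$ gives
$O(K_2^2/\Delta)=O(\kappa P/\Delta)$ bases.

In the restricted case, there are $\ll1+K_1^2/\Delta\ll P/\Delta$ choices for
$\bk$. Given $\bk$, we have $\bl=\pm\bl_0+m\bk$ for a fixed $\bl_0$ and some
$m\in\ZZ$. The vector $p$ is parallel to $\pm\bl_0+(m+\kappa\cot\theta)\bk$. Since
$\kappa\cot\theta\ll1$, only $O(1)$ values of $m$ are possible. This proves the
claim.

\subsection{Conclusion}

Changing variables from $\theta$ to $p$, we find
\[
\sum_{\bk,\bl}\lambda\big(\Gamma_A(\bk,\bl)\big)
\ll\kappa\sum_{\Delta(\Pi)\ll X}\Big(\frac X{\Delta(\Pi)}\Big)^2\sigma(\Pi),
\]
without the factor $\kappa$ in the restricted case. Split the sum according to
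$X_1$.

For $X_1\ge R^{1/1000}$ we have $X_1^{10^{-8}}\le H\le X_1^{1/1000}$, because
$R^{10^{-8}}\le H\le R^{10^{-6}}$ and $X_1\ll R^{2/3}$. So the second bound of
Proposition~\ref{prop:planes} applies. For smaller $X_1$ we use the first bound.
The sum is therefore
\[
\ll\kappa A^C\big(X^4(\eps^c+R^{-c})+X^2R^{9/1000}\big).
\]
Insert this into~\eqref{eq:V} with $N>C$. Since $X=P\eta$ and $P\ge R^{1/50}$,
\[
\mathcal V\ll\kappa P^3\big(\eta^2(\eps^c+R^{-c})+P^{-2}R^{9/1000}\big)
\ll\kappa P^3\big((T/R)^2\eps^c+R^{-c}\big).
\]
In the restricted case the factor $\kappa$ is again absent. This proves
Lemma~\ref{lem:key}, and with it Theorems~\ref{thm:main} and~\ref{thm:inhom}.
\qed

\end{document}
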